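# Effective soliton formation and threshold bounds for the focusing energy-critical wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the focusing energy-critical wave equation in dimensions $3$, $4$ and $5$, without symmetry assumptions. Kenig and Merle proved scattering below the ground state $W$. Duyckaerts, Kenig and Merle proved that a bounded solution of any size which does not scatter develops a solitary wave. Both proofs use compactness and give no bounds. We prove effective versions of both results. A solution of energy norm at most $A$ whose scattering size exceeds $\exp\exp((A/\varepsilon)^C)$ contains an $\varepsilon$-approximate travelling wave of speed at most $1-A^{-C}$. Below the ground state, the scattering size of every solution is determined by its closest approach to $W$, up to an effectively computable additive constant.

## 1. Introduction

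Let $d\in\{3,4,5\}$ and $p=\frac{d+2}{d-2}$. We study real-valued solutions of
$$\Box u=f(u):=|u|^{p-1}u,\qquad \Box=\partial_t^2-\Delta,\qquad x\in\mathbb R^d. \tag{1.1}$$
No symmetry is imposed. We write $u[t]=(u(t),u_t(t))$, $\mathcal H=\dot H^1\times L^2$, and
$$\alpha=\frac{d-2}2,\qquad 2^*=p+1,\qquad q=\frac{2(d+1)}{d-2}.$$
The energy
$$E(u)=\int_{\mathbb R^d}\frac12|\nabla_{t,x}u|^2-\frac1{2^*}|u|^{2^*}\,dx$$
is conserved. It is invariant under the scaling $u\mapsto\lambda^\alpha u(\lambda t,\lambda x)$.

A solution on an interval $I$ is a function with $u[\cdot]\in C(I;\mathcal H)$ and $u\in L^p_{\rm loc}(I;L^{2p})$ which satisfies (1.1). Its *scattering size* on a set $\Omega$, or on a time interval $J$, is
$$S(\Omega)=\iint_\Omega|u|^q\,dx\,dt,\qquad S(J)=S(J\times\mathbb R^d).$$
Data in $\mathcal H$ determine a unique maximal solution. If $S$ is finite on the maximal interval, then the solution is global and scatters [KM]. The basic non-scattering solution is the ground state
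$$W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\alpha},\qquad -\Delta W=W^p .$$
The linearized operator $-\Delta-pW^{p-1}$ has exactly one negative eigenvalue. It is simple, and we denote it by $-\omega^2$.

The following qualitative picture is known.

- If $E(u)<E(W)$ and $\|\nabla u(0)\|_2<\|\nabla W\|_2$, then $u$ scatters, and $S(\mathbb R)$ is bounded by some function of the energy (Kenig–Merle [KM]).
- Let $\mathcal I(\varepsilon)$ be the supremum of $S(\mathbb R)$ over those solutions with $E(u)\le E(W)-\varepsilon^2$. Then $\mathcal I(\varepsilon)/|\log\varepsilon|\to\frac2\omega\int W^q$ as $\varepsilon\to0$ (Duyckaerts–Merle [DM]).
- A solution of any size which stays bounded in $\mathcal H$ and does not scatter converges locally to a solitary wave, after rescaling and along a sequence of times (Duyckaerts–Kenig–Merle [DKM]). Duyckaerts, Jia, Kenig and Merle [DJKM] upgraded this to soliton resolution along a sequence of times.

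All of these results rest on profile decompositions and arguments by contradiction. They give no numerical bound for $\mathcal I(\varepsilon)$ outside the small data regime. Nor do they say how much scattering size a large solution can accumulate before a solitary wave must appear. These are the two questions answered here.

For the defocusing equation in three dimensions, Tao [T] obtained an exponential bound; see also [Do]. These arguments use the positivity of the energy flux, which fails for (1.1). For focusing equations, Dodson and Murphy [DoM] proved scattering below the ground state for an energy-subcritical Schrödinger equation without concentration compactness. Gómez and Krieger [GK] obtained effective bounds and a logarithmic threshold law for radial solutions of the cubic Klein–Gordon equation in $\mathbb R^3$, which is also energy-subcritical. For (1.1), concentration can occur at any point and at any scale, and we know of no earlier effective bound.

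Our first result has no restriction on the size of the solution.

**Theorem 1.1.** *There is an effectively computable constant $C=C(d)$ with the following property. Let $A\ge2$ and $0<\varepsilon\le\frac12$. Let $u$ solve (1.1) on an interval $I$, with*
$$\sup_{t\in I}\|u[t]\|_{\mathcal H}\le A,\qquad S(I)\ge\exp\exp\big((A/\varepsilon)^C\big).$$
*Then there are $t_0\in I$, $x_0\in\mathbb R^d$, $\lambda_0>0$ and $\ell\in\mathbb R^d$, with $|\ell|\le1-A^{-C}$, such that*
$$U(t,x)=\lambda_0^\alpha\, u(t_0+\lambda_0t,\,x_0+\lambda_0x)$$
*is defined for $|t|\le1/\varepsilon$ and satisfies*
$$\Big|\int_{|x|<1}U(0,x)\,dx\Big|\ge A^{-C},\qquad \int_{|t|\le1/\varepsilon}\int_{|x|\le1/\varepsilon}|\partial_tU+\ell\cdot\nabla U|^2\,dx\,dt\le\varepsilon. \tag{1.2}$$

**Remark.** The bound on $\ell$ and the lower bound in (1.2) do not depend on $\varepsilon$. If $S(I)=\infty$, we may let $\varepsilon\to0$, and any weak limit of the functions $U$ is a nonzero solitary wave of speed less than $1$. For fixed $\varepsilon$, the theorem asserts approximate invariance under a timelike translation. It does not estimate the distance to the set of exact solitary waves, which is not classified. We do not claim that the double exponential is optimal.

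Below the ground state we obtain a sharp statement. Put
$$\delta(t)=1-\frac{\|\nabla u(t)\|_2^2}{\|\nabla W\|_2^2}.$$
In this regime, when $\delta(t)$ is small, it is comparable to the distance in $\mathcal H$ from $u[t]$ to the translates and dilates of $(\pm W,0)$.

**Theorem 1.2.** *There is an effectively computable constant $C_*=C_*(d)$ with the following property. Let $u$ be a maximal solution with $E(u)<E(W)$ and $\|\nabla u(0)\|_2<\|\nabla W\|_2$. Then $u$ is global, $\delta_*:=\inf_t\delta(t)>0$, and*
$$\Big|S(\mathbb R)-\frac2\omega\log\frac1{\delta_*}\int_{\mathbb R^d} W^q\Big|\le C_*. \tag{1.3}$$
*Moreover, for $\varepsilon>0$ with $\varepsilon^2\le E(W)$,*
$$\Big|\mathcal I(\varepsilon)-\frac2\omega\log\frac1\varepsilon\int_{\mathbb R^d} W^q\Big|\le C_*. \tag{1.4}$$

**Remark.** The proof uses neither the scattering theorem of [KM] nor the classification of threshold solutions. In particular, it gives a proof of the former without compactness. Estimate (1.4) replaces the ineffective error $o(|\log\varepsilon|)$ of [DM] by a computable constant. For $d=3,5$, Krieger, Nakanishi and Schlag [KNS] proved by compactness that the scattering size accumulated away from the ground state is uniformly bounded.

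The proofs have three stages. In Sections 2–6 we show that a solution with large scattering size is almost self-similar in some light cone, almost zero just outside the cone, and not outgoing. In Section 7 a Carleman estimate shows that such a solution concentrates at a small scale, which gives Theorem 1.1. In Sections 8 and 9 we show that below the ground state such a solution must come close to $W$, and we compute the time it spends there.

## 2. Solutions of arbitrary energy

The letters $C,c>0$ and all implicit constants depend only on $d$ and are effectively computable. They may change from line to line. Since $A\ge2$, constants can be absorbed into powers $A^C$.

We write $B_R$ for the ball of radius $R$ about the origin, and $B=B_1$. The radial variable is $r$, and $\nabla^{\rm ang}$ is the angular part of the gradient. We fix a smooth radial cutoff $0\le\chi\le1$, equal to $1$ on $B$ and supported in $B_2$.

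We use the following standard facts; see [KM, Section 2].

- *Strichartz estimates.* If $\frac94\le q_1\le\infty$ and $\frac1{q_1}+\frac d{q_2}=\alpha$, then
$$\|v\|_{L^{q_1}_tL^{q_2}_x}+\|v[\cdot]\|_{L^\infty_t\mathcal H}\lesssim\|v[t_0]\|_{\mathcal H}+\|\Box v\|_{L^1_tL^2_x}.$$
The pairs $(p,2p)$ and $(q,q)$ lie in the interior of this range.
- *Small data.* If $\|u[t_0]\|_{\mathcal H}\le c$, the solution is global and all the norms on the left above are $\lesssim\|u[t_0]\|_{\mathcal H}$.
- *Finite speed of propagation.* Two solutions whose data agree on an open set agree on its domain of dependence.

The multiplier identities below hold for solutions in the energy class. Indeed $f(u)\in L^1_{\rm loc}L^2$, so one may approximate the data and the source of the linear equation by smooth functions, and use the chain rule for the potential terms.

Introduce similarity variables by
$$u(t,x)=t^{-\alpha}w(s,y),\qquad s=\log t,\quad y=x/t.$$
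Then (1.1) becomes
$$w_{ss}-2y\cdot\nabla w_s-(d-1)w_s+\mathcal Lw=f(w), \tag{2.1}$$
where
$$\mathcal Lw=-\operatorname{div}\big(\nabla w-y\,(y\cdot\nabla w)\big)-y\cdot\nabla w+\alpha(\alpha+1)w .$$
With $\Lambda=y\cdot\nabla+\alpha$ we have
$$\|\nabla w(s)\|_2=\|\nabla u(t)\|_2,\qquad\|w_s(s)-\Lambda w(s)\|_2=\|u_t(t)\|_2. \tag{2.2}$$
We also set
$$Q(w)=\int_B|\nabla w|^2-(y\cdot\nabla w)^2+\frac{d^2}4w^2\,dy\ \ge0 .$$

Both theorems depend on the following proposition.

**Proposition 2.1.** *There are constants $C_1\le C_2$ with the following property. Let $A\ge2$, $\eta=A^{-C_1}$ and $0<\sigma\le A^{-C_2}$. Let $u$ solve (1.1) on $I$, with $\sup_I\|u[t]\|_{\mathcal H}\le A$ and $S(I)\ge\exp(\sigma^{-C_2})$. After a translation, a rescaling and possibly a reversal of time, we have $[e^{-2},e^2]\subset I$ and*
$$\int_{1\le|y|\le2}w_s^2+|\nabla w|^2+w^2+|w|^{2^*}\,dy\le\sigma^2\qquad(|s|\le2), \tag{2.3}$$
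$$\int_{-2}^2\int_Bw_s^2\,dy\,ds\le\sigma^2, \tag{2.4}$$
$$\int_Bw_s^2\,dy+Q(w(s))\ge\eta\qquad(|s|\le2). \tag{2.5}$$

To prove it, we first find a point of spacetime around which the scattering size is spread over many scales. By pigeonholing, the solution is small outside a light cone over a long range of these scales. This gives (2.3), and a Morawetz estimate then gives (2.4). If (2.5) failed at any time, the solution would be outgoing and would disperse, leaving no scattering size for the larger scales.

## 3. Bootstrap argument for outgoing data

For $v\in\dot H^1$ put
$$a(v)=\int\Big(\partial_rv+\frac{\alpha v}r\Big)^2,\qquad b(v)=\int|\nabla^{\rm ang}v|^2+\frac{\alpha^2v^2}{r^2},\qquad P(v)=\int|v|^{2^*}.$$
Integration by parts gives $a(v)+b(v)=\|\nabla v\|_2^2$. With $D_W=\|\nabla W\|_2^2=P(W)$, the sharp Sobolev inequality reads
$$P(v)^{d-2}\le D_W^{-2}\|\nabla v\|_2^{2d}. \tag{3.1}$$

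**Lemma 3.1.** *For every $v\in\dot H^1$ we have $P(v)^{d-2}\le13\,D_W^{-2}\,a(v)\,b(v)^{d-1}$.*

*Proof.* Let $v\ne0$, and write $v=r^{-\alpha}\phi(\log r,x/r)$ with $\phi$ defined on $\mathbb R\times\mathbb S^{d-1}$. Then
$$a=\int\phi_\tau^2,\qquad b=\int|\nabla_{\mathbb S^{d-1}}\phi|^2+\alpha^2\phi^2,\qquad P=\int|\phi|^{2^*}.$$
Replacing $\phi(\tau,\cdot)$ by $\phi(k\tau,\cdot)$ changes $(a,b,P)$ into $(ka,b/k,P/k)$. Hence (3.1) gives
$$P^{d-2}\le D_W^{-2}k^{-2}(k^2a+b)^d\qquad\text{for all }k>0.$$
The choice $k^2=b/((d-1)a)$ yields the constant $d^d/(d-1)^{d-1}$, which is less than $13$ for $d\le5$. ∎

For a free wave $v$ with compactly supported data, define
$$\mathcal K(t)=\|v(t)\|_2^2+\sum_Z\|Zv(t)\|_2^2 .$$
Here $Z$ runs over $t\partial_t+x\cdot\nabla$, the boosts $t\partial_j+x_j\partial_t$, and the rotations $x_i\partial_j-x_j\partial_i$. For $d\ge3$, $\mathcal K(t)$ is comparable, with explicit constants, to the conserved conformal energy [Hö, Section 6.3]. In particular $\mathcal K(t)\lesssim\mathcal K(1)$.

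**Lemma 3.2.** *Let $g=g_1+g_2\in\mathcal H$, where $g_1$ has compact support, $\|g_1\|_{\mathcal H}\lesssim A$ and $\|g_2\|_{\mathcal H}\le\kappa$. Suppose that the free wave $v$ with $v[1]=g_1$ satisfies $\mathcal K(1)\le\kappa^2$. If $\kappa\le A^{-C}$, then the solution of (1.1) with data $g$ at $t=1$ exists for all $t\ge1$, and $S([1,\infty))\le A^C\kappa^c$.*

*Proof.* The angular part of $t\nabla v+xv_t$ is $t\nabla^{\rm ang}v$. Also
$$(t^2-r^2)v_r=t(tv_r+rv_t)-r(tv_t+rv_r).$$
Hence, for $t\ge1$,
$$\|\nabla^{\rm ang}v(t)\|_2+\|\nabla v(t)\|_{L^2(B_{t/2})}\lesssim\kappa/t.$$
Hardy's inequality gives
$$\|v/r\|_2\lesssim\|\nabla v\|_{L^2(B_{t/2})}+t^{-1}\|v\|_2\lesssim\kappa/t.$$
Thus $b(v(t))\lesssim\kappa^2$, and Lemma 3.1 yields $\|v(t)\|_{2^*}\lesssim A^{1/d}\kappa^{1-1/d}$. The same bound holds for the free evolution of $g$.

Interpolate with the Strichartz norm for $q_1=\frac94$. The free evolution of $g$ on $[1,\infty)$ then has norm at most $A^C\kappa^c$ in both $L^p_tL^{2p}_x$ and $L^q_{t,x}$. Since $\|f(u)\|_{L^1L^2}=\|u\|_{L^pL^{2p}}^p$, the usual contraction argument concludes the proof. ∎

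## 4. Morawetz and virial estimates

In this section $u$ is a solution with $\|u[t]\|_{\mathcal H}\le A$. The first lemma is a version of the Morawetz estimate of [DJKM], which in turn goes back to [KM, Section 6]. Smallness outside the cone replaces the control of the flux.

**Lemma 4.1.** *Let $0<\sigma_0\le\frac12$, and let $J$ be a compact $s$-interval with $|J|\ge1/\sigma_0$. Suppose that the left side of (2.3) is $\lesssim\sigma_0^2$ for all $s\in J$. Then*
$$\frac1{|J|}\int_J\int_Bw_s^2\,dy\,ds\lesssim A^{2^*}\sigma_0^{1/2}.$$

*Proof.* Let $\varrho(r)=(1+\sigma_0-r^2)^{-1/2}$ for $r\le1$. Extend it smoothly, with support in $r<2$, so that $|\varrho|\lesssim\sigma_0^{-1/2}$ and $|\varrho'|\lesssim\sigma_0^{-3/2}$. Put
$$\mathcal E(s)=\int\varrho\Big[\frac12\big(w_s^2+|\nabla w|^2-(y\cdot\nabla w)^2+\alpha(\alpha+1)w^2\big)-\frac{|w|^{2^*}}{2^*}\Big]dy .$$
Then $|\mathcal E|\lesssim A^{2^*}\sigma_0^{-1/2}$. Multiplying (2.1) by $\varrho w_s$ gives
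$$\mathcal E'=-\int(\varrho+r\varrho')w_s^2-\int\big((1-r^2)\varrho'-r\varrho\big)w_rw_s .$$
The region $r\ge1$ contributes $O(\sigma_0^{-3/2}\sigma_0^2)$. In $B$ we have $\varrho'=r\varrho^3$, so the total integrand is
$$-(1+\sigma_0)\varrho^3w_s^2+\sigma_0r\varrho^3w_rw_s\le-\tfrac12\varrho^3w_s^2+\tfrac12\sigma_0^2\varrho^3w_r^2\le-\tfrac14w_s^2+\sigma_0^{1/2}w_r^2 .$$
Thus $\mathcal E'\le-\frac14\int_Bw_s^2+CA^2\sigma_0^{1/2}$. Integrate over $J$. ∎

Fix $\varphi\in C_c^\infty((-1,1))$ with $\varphi\ge0$ and $\int\varphi=1$, and write $\langle F\rangle=\int\varphi(s)F(s)\,ds$. The next lemma contains a virial identity of the kind used in [JK, DJKM]. It also shows that little potential energy lies near the light cone.

**Lemma 4.2.** *Assume (2.3) and (2.4), with $\sigma\le1$. Then*
$$\Big|\Big\langle Q(w)-\int_B|w|^{2^*}\Big\rangle\Big|\lesssim A\sigma. \tag{4.1}$$
*Moreover, if $\sigma^{1/2}\le\tau\le\frac14$, then*
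$$\sup_{|s|\le1}\|w(s)\|_{L^2(1-2\tau\le|y|\le1)}\lesssim A\tau,\qquad\Big\langle\int_{1-\tau\le|y|\le1}|w|^{2^*}\Big\rangle\le A^C\tau. \tag{4.2}$$

*Proof.* By (2.3) and (2.4), $w_s$ has norm $\lesssim\sigma$ in $L^2([-2,2]\times B_2)$. Multiply (2.1) by $\varphi(s)k(r)w$, where $k$ is supported in $B_2$. After integration by parts, the terms containing $s$-derivatives contribute $O(A\sigma\|k\|_{C^1})$. Therefore
$$\Big\langle\int k\big[(1-r^2)w_r^2+|\nabla^{\rm ang}w|^2-|w|^{2^*}+\alpha(\alpha+1)w^2\big]+\big[(1-r^2)k'-rk\big]ww_r\Big\rangle=O(A\sigma\|k\|_{C^1}). \tag{4.3}$$
Take $k=\chi$. We have $-\int\chi\,rww_r=\frac d2\int_Bw^2+O(\sigma^2)$ and $\alpha(\alpha+1)+\frac d2=\frac{d^2}4$. This gives (4.1).

By (2.3), the trace of $w$ on the unit sphere has $L^2$ norm $\lesssim\sigma$. Integrating $w_r$, we see that the traces on the spheres of radius $r\in[1-2\tau,1]$ have norm $\lesssim\sigma+A\tau^{1/2}$. This proves the first bound in (4.2).

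For the second, let $0\le k_0\le1$ vanish for $r\le1-2\tau$, equal $1$ for $r\ge1-\tau$, and satisfy $|k_0'|\lesssim1/\tau$. Use (4.3) with $k=k_0\chi$. The coefficient of $ww_r$ is bounded, so the first bound in (4.2) gives
$$\Big\langle\int_Bk_0\big[(1-r^2)w_r^2+|\nabla^{\rm ang}w|^2-|w|^{2^*}\big]\Big\rangle=O(A^2\tau). \tag{4.4}$$

Next multiply (2.1) by $\varphi(s)h(r)w_r$, where $h=\chi\int_0^rk_0$. In $B$ we have $0\le h\le2\tau$ and $h'=k_0$. The term $-2y\cdot\nabla w_s$ contributes
$$\iint\varphi'\,hr\,w_r^2=O(A^2\tau).$$
The other terms with $s$-derivatives contribute $O(A\sigma)$ after integration by parts. In the remaining terms, every expression in which $h$ is undifferentiated is $O(A^C\tau)$, and the region $r\ge1$ contributes $O(\sigma^2)$. We obtain
$$\Big\langle\int_Bk_0\Big[\frac12(1-r^2)w_r^2-\frac12|\nabla^{\rm ang}w|^2+\frac{|w|^{2^*}}{2^*}\Big]\Big\rangle=O(A^C\tau).$$
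Adding one half of (4.4) gives
$$\frac1d\Big\langle\int_Bk_0|w|^{2^*}\Big\rangle=\Big\langle\int_Bk_0(1-r^2)w_r^2\Big\rangle+O(A^C\tau).$$
Since $1-r^2\le4\tau$ on the support of $k_0$, the proof is complete. ∎

## 5. Locating the vertex of the cone

We now find a point around which the scattering size occupies many scales. The selection of nested intervals is in the spirit of [B, T].

**Lemma 5.1.** *Let $n\ge1$. Suppose that $\sup_I\|u[t]\|_{\mathcal H}\le A$ and $S(I)\ge\exp(A^Cn)$. After a translation and possibly a reversal of time, we have $0\in I$, and there are positive radii $\rho_0,\dots,\rho_n$ with $\rho_j\ge4\rho_{j-1}$, and sets*
$$\Omega_j\subset\{(t,x):\ t\in I,\ \rho_{j-1}\le t\le\rho_j,\ |x|\le7\rho_j\},\qquad1\le j\le n,$$
*such that $S(\Omega_j)\ge A^{-C}$.*

*Proof.* *Choice of the time.* Let $n'$ be an integer of size $A^Cn$, to be fixed below. Choose a compact interval $J_0\subset I$ with $S(J_0)=4^{n'}$.

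Given $J_k$, divide it into four consecutive closed intervals of equal scattering size. Let $J_{k+1}$ be a shortest one, and let $J_k'$ be another one which is not adjacent to it. Put $R_k=|J_k|$, so that $R_{k+1}\le R_k/4$. The intervals $J_k'$ and $J_{k+1}$ are separated by an interval of length at least $R_{k+1}$.

Translate time so that $0\in J_{n'}$. Then, for $0\le k<n'$,
$$J_k'\subset\{R_{k+1}\le|t|\le R_k\},\qquad S(J_k')\ge1 .$$
After possibly reversing time, at least half of the $J_k'$ lie in $\{t>0\}$. We keep only these.

*Choice of the position.* Let $\mu=(|\nabla u|^2+u_t^2+|u|^{2^*})(0,x)\,dx$. Its total mass is at most $A^C$. Fix $k$ and tile $\mathbb R^d$ by cubes $\Gamma$ of side $R_k$. Let $\Gamma^*$ be the concentric cube of side $5R_k$.

Suppose that $\mu(\Gamma^*)\le\eta_0$, where $\eta_0$ is small. Cut off $u[0]$ to $\Gamma^*$, leaving it unchanged on the concentric cube of side $4R_k$. The resulting data have norm $\lesssim\mu(\Gamma^*)^{1/2^*}$. Small data theory and finite speed of propagation give
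$$S(J_k'\times\Gamma)\lesssim\mu(\Gamma^*)^{q/2^*}=\mu(\Gamma^*)^{1+1/d}.$$
These cubes contribute at most $A^C\eta_0^{1/d}$ to $S(J_k')$. This is at most $\frac12$ for a suitable $\eta_0=A^{-C}$. There are at most $A^C/\eta_0$ other cubes. Hence one of them, $\Gamma_k$, satisfies
$$\mu(\Gamma_k^*)>\eta_0,\qquad S(J_k'\times\Gamma_k)\ge A^{-C}.$$

Now $\int\sum_k\mathbf 1_{\Gamma_k^*}\,d\mu\ge n'\eta_0/2$. So some point belongs to at least $n'A^{-C}$ of the cubes $\Gamma_k^*$. We fix $n'$ so that this number is at least $n$, and we move the point to the origin. For these indices $\Gamma_k\subset B_{7R_k}$, because $3\sqrt d<7$.

Let $\rho_1<\dots<\rho_n$ be $n$ of the corresponding radii $R_k$, and let $\Omega_j$ be the corresponding sets $J_k'\times\Gamma_k$. Finally put $\rho_0=R_{n'}$. ∎

## 6. Proof of Proposition 2.1

Put $\sigma_0=\sigma^8$, $N=\lceil1/\sigma_0\rceil+6$ and $n=N\lceil CA^2\sigma_0^{-2}\rceil$. If $C_2$ is large, Lemma 5.1 applies with this $n$.

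*(i) Smallness outside a cone.* By Hardy's inequality, $|\nabla u|^2+u_t^2+u^2/|x|^2$ has integral $\lesssim A^2$ at time $0$. By pigeonholing, there is $j$ such that, with $R_-=\rho_j$ and $R_+=\rho_{j+N}$,
$$\int_{R_-\le|x|\le R_+}\Big(|\nabla u|^2+u_t^2+\frac{u^2}{|x|^2}\Big)(0,x)\,dx\le\sigma_0^2 .$$
Let $\tilde u$ be the solution with data $\big(\chi(2x/R_+)-\chi(x/R_-)\big)u[0]$. It is global, and $\|\tilde u[t]\|_{\mathcal H}\lesssim\sigma_0$. For nonnegative $t\in I$ it agrees with $u$ in the region $2R_-+t<|x|<R_+/2-t$.

Let $\Omega=\Omega_{j+N-4}$ and $T=\rho_{j+N-5}$. Translate time so that the initial time becomes $2R_-$. Then $[2R_-,T]\subset I$, and
$$u=\tilde u\quad\text{for }\ 2R_-\le t\le T,\ \ t<|x|\le R_+/4, \tag{6.1}$$
$$\Omega\subset\{t\ge T,\ t+|x|\le R_+/16\},\qquad S(\Omega)\ge A^{-C}. \tag{6.2}$$
The interval $J=[\log(2R_-),\log T]$ has length at least $1/\sigma_0$. By (6.1), the left side of (2.3) is $\lesssim\sigma_0^2$ for every $s\in J$.

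*(ii) The solution is never outgoing.* Suppose that (2.5) fails at some $s_1=\log t_1\in J$. By (6.1),
$$g:=\chi(8x/R_+)\,u[t_1]=\chi(x/t_1)\,u[t_1]+\big(\chi(8x/R_+)-\chi(x/t_1)\big)\tilde u[t_1]=:g_1+g_2,$$
and $\|g_2\|_{\mathcal H}\lesssim\sigma_0$.

Rescale so that $t_1=1$. At that time the functions $Zu$ are
$$w_s-\alpha w,\qquad\nabla w-y\,(y\cdot\nabla w)+y\,(w_s-\alpha w),\qquad y_i\partial_jw-y_j\partial_iw .$$
In $B$, their squares are $\lesssim w_s^2+w^2+|\nabla w|^2-(y\cdot\nabla w)^2$. The region $1\le|y|\le2$ is controlled by step (i). Hence the free wave with data $g_1$ has $\mathcal K(1)\lesssim\eta+\sigma_0^2\lesssim\eta$.

By Lemma 3.2, the solution with data $g$ has scattering size at most $A^C\eta^c$ in the future. By (6.2) and finite speed of propagation, it agrees with $u$ on $\Omega$. This contradicts (6.2) if $C_1$ is large. Hence (2.5) holds on all of $J$.

*(iii) Almost self-similarity.* By Lemma 4.1, $J$ contains an interval of length $4$ on which
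$$\int\!\!\int_Bw_s^2\,dy\,ds\lesssim A^{2^*}\sigma^4 .$$
If $C_2$ is large, the left side is at most $\sigma^2$. A rescaling of $u$ moves this interval to $[-2,2]$, and (2.3)–(2.5) follow. ∎

## 7. Extracting the travelling wave

Kenig and Merle exclude exactly self-similar solutions supported in a light cone by unique continuation [KM, Section 6]. We need a quantitative version. It rests on the following stability statement for Pohozaev's nonexistence theorem.

Let $G$ be the Dirichlet Green operator of $-\Delta$ in $B$. Put $m=\frac34\,2^*$, so that $\max\{2,\frac d{d-2}\}<m<2^*$. By the Hardy–Littlewood–Sobolev inequality,
$$\|G(Vh)\|_{L^k}\lesssim\|V\|_{L^{d/2}}\|h\|_{L^k}\qquad\text{for }k\in\{m,4p\}. \tag{7.1}$$
Also $G$ maps $L^{2^*}$ and $L^4$ into $L^\infty$, because both exponents exceed $d/2$.

**Lemma 7.1.** *There is $c_0>0$ with the following property. Let $M\ge2$ and $0<\xi\le1$. Let $\Psi=\Psi_1+\Psi_2$ be a function on $B$ with*
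$$\|\Psi_1\|_{2^*}\le c_0,\qquad\|\Psi_2\|_\infty\le M,\qquad\|\Psi-Gf(\Psi)\|_m\le\xi .$$
*Then $\|\Psi\|_2\le\exp(M^C)\,\xi^c$.*

*Proof.* *Regularization.* Write $|\Psi|^{p-1}=V_1+V_2$, where $V_1$ is the restriction to $\{|\Psi|>2M\}$. Then $\|V_1\|_{d/2}\lesssim c_0^{p-1}$ and $V_2\le M^C$. For small $c_0$, (7.1) shows that $GV_1$ has norm at most $\frac12$ on $L^m$ and on $L^{4p}$. Define
$$\Psi'=(1-GV_1)^{-1}G(V_2\Psi),\qquad v=Gf(\Psi').$$
Then $\|\Psi'\|_{4p}\le M^C$. Since $(1-GV_1)(\Psi-\Psi')=\Psi-Gf(\Psi)$, we also have $\|\Psi-\Psi'\|_m\le2\xi$.

It follows that $v\in H^2\cap H^1_0\cap L^\infty$, with norms at most $M^C$. By (7.1),
$$\|v-\Psi\|_m\le\|G(f(\Psi')-f(\Psi))\|_m+\xi\le M^C\xi .$$
Interpolation between $L^m$ and $L^{4p}$ gives $\|v-\Psi'\|_{2p}\le M^C\xi^c$. Therefore
$$-\Delta v=f(v)+F,\qquad F=f(\Psi')-f(v),\qquad\|F\|_2\le M^C\xi^c .$$

*Boundary data.* Multiplying by $\Lambda v$ gives Pohozaev's identity
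$$\frac12\int_{\partial B}(\partial_nv)^2=-\int_BF\,\Lambda v\le M^C\xi^c .$$

*Carleman estimate.* We use a linear weight, as in [BU]. Let $z_1$ be the first coordinate, let $\tau\ge1$, and put $h=e^{\tau z_1}v$. Then
$$e^{\tau z_1}\Delta v=(\Delta+\tau^2)h-2\tau\partial_1h .$$
Since $h$ vanishes on $\partial B$,
$$\int_B\partial_1h\,(\Delta+\tau^2)h=\frac12\int_{\partial B}n_1(\partial_nh)^2,\qquad\|h\|_2\le2\|\partial_1h\|_2 .$$
Expanding the square, we find
$$\tau^2\|e^{\tau z_1}v\|_2^2\le\|e^{\tau z_1}\Delta v\|_2^2+2\tau e^{2\tau}\int_{\partial B}(\partial_nv)^2 .$$
Take $\tau=1+2\|v\|_\infty^{p-1}\le M^C$. The contribution of $f(v)$ can then be absorbed on the left. Hence $\|v\|_2\le\exp(M^C)\xi^c$, and the lemma follows. ∎

**Proof of Theorem 1.1.** Put
$$\nu=A^{-C_3},\qquad\theta=\nu\varepsilon^2,\qquad\sigma=\exp(-\theta^{-C_4}),$$
where $C_3$ is chosen large first, and then $C_4$. If the constant in the theorem is large enough, Proposition 2.1 applies with this $\sigma$. The conclusion of the theorem is invariant under the symmetries used there, with $\ell$ changing sign under time reversal. By (2.4), (2.5) and (4.1),
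$$\Big\langle\int_B|w|^{2^*}\Big\rangle\ge\frac\eta2. \tag{7.2}$$

Call $s\in[-1,1]$ *good* if
$$\int_{s-\tau}^{s+\tau}\|w_s(s')\|^2_{L^2(B_2)}\,ds'\le\sigma\tau\qquad\text{for all }0<\tau\le1 .$$
By (2.3), (2.4) and the maximal inequality, the remaining times have measure $\lesssim\sigma$. Let $w_\lambda(s,y)$ be the average of $w(s)$ over the ball of centre $y$ and radius $\lambda$. We distinguish two cases.

*(i) Concentration at a small scale.* Suppose that
$$\lambda^\alpha|w_\lambda(s_0,\ell)|\ge\nu\qquad\text{for some good }s_0,\ \text{some }|\ell|\le1-\nu,\ \text{and some }0<\lambda\le\theta .$$
Take $t_0=e^{s_0}$, $x_0=t_0\ell$ and $\lambda_0=\lambda t_0$. Then $U(0,x)=\lambda^\alpha w(s_0,\ell+\lambda x)$, which gives the first bound in (1.2).

For the second, we use
$$u_t+\ell\cdot\nabla u=t^{-\alpha-1}\big(w_s+(\ell-y)\cdot\nabla w-\alpha w\big).$$
The region of integration in (1.2) corresponds to $|s-s_0|+|y-\ell|\lesssim\lambda/\varepsilon$. On this region, the last two terms in the parentheses have $L^2_y$ norm $\lesssim A\lambda/\varepsilon$. Since $s_0$ is good, the integral in (1.2) is
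$$\lesssim\frac1\lambda\cdot\frac\lambda\varepsilon\Big(\sigma+\frac{A^2\theta^2}{\varepsilon^2}\Big)=\frac\sigma\varepsilon+A^2\nu^2\varepsilon .$$
It is therefore at most $\varepsilon$, and the theorem holds in this case.

*(ii) No concentration.* Suppose that case (i) does not occur. We shall contradict (7.2).

We begin with Hedberg's argument [He]. Let $s$ be good, $|y|\le1-\nu$ and $\lambda\le\theta$. Denote the maximal operator by $\mathcal M$. By Poincaré's inequality and our assumption,
$$|w_\lambda-w_{\lambda/2}|\lesssim\min\{\lambda\,\mathcal M|\nabla w|,\ \nu\lambda^{-\alpha}\}.$$
Summing over $\lambda=2^{-j}\theta$ gives $|w-w_\theta|\lesssim(\mathcal M|\nabla w|)^{2/2^*}\nu^{2/d}$ almost everywhere. Including the times which are not good, we obtain
$$\Big\langle\int_{B_{1-\nu}}|w-w_\theta|^{2^*}\Big\rangle\le A^C(\nu+\sigma)\le A^C\nu. \tag{7.3}$$

Let $\bar w=\langle w\rangle$. By (2.4), $\|w(s)-\bar w\|_{L^2(B)}\lesssim\sigma$ for $|s|\le1$. Interpolation gives $\|w(s)-\bar w\|_{L^m(B)}\lesssim A\sigma^c$. Define $m_0$ by $\frac1{m_0}=\frac1m+\frac2d$, so that $G$ maps $L^{m_0}$ into $L^m$. Averaging (2.1), we find
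$$\mathcal L\bar w=f(\bar w)+e_1+e_2,\qquad\|e_1\|_{H^{-1}(B)}\lesssim\sigma,\qquad\|e_2\|_{L^{m_0}(B)}\le A^C\sigma^c. \tag{7.4}$$
Here $e_1$ collects the terms with $s$-derivatives, and $e_2=\langle f(w)\rangle-f(\bar w)$.

For $|z|<1$ define
$$y(z)=\frac{2z}{1+|z|^2},\qquad\Phi(z)=\Big(\frac2{1+|z|^2}\Big)^\alpha\bar w(y(z)).$$
This change of variables turns $\mathcal L$ into the Laplacian:
$$-\Delta\Phi(z)=\Big(\frac2{1+|z|^2}\Big)^{p\alpha}(\mathcal L\bar w)(y(z)). \tag{7.5}$$
To see this, let $\bar u=t^{-\alpha}\bar w(x/t)$. Then $\Box\bar u=t^{-\alpha-2}\mathcal L\bar w$ and $\Phi(z)=\bar u\big(\frac{1+|z|^2}2,z\big)$. The chain rule gives
$$\Delta\Phi=-\Box\bar u+2\big(t\partial_t+x\cdot\nabla+\tfrac d2\big)\bar u_t .$$
The last term vanishes because $\bar u_t$ is homogeneous of degree $-d/2$. Since $\alpha+2=p\alpha$, (7.5) follows.

We have $1-|y|\simeq(1-|z|)^2$ and $dy\simeq(1-|z|)\,dz$. Let $\kappa=\sigma^{c_1}$, where $0<c_1\le\frac14$ is a small constant. Applying (4.2) on dyadic shells gives, for $\kappa\le\tau\le\frac18$,
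$$\int_{\kappa\le1-|z|\le\tau}|\Phi|^{2^*}dz\le A^C\tau,\qquad\|\Phi\|_{L^2(\kappa\le1-|z|\le2\kappa)}\lesssim A\kappa^{3/2}. \tag{7.6}$$
Let $0\le\zeta\le1$ equal $1$ for $|z|\le1-2\kappa$, vanish for $|z|\ge1-\kappa$, and satisfy $|\nabla^j\zeta|\lesssim\kappa^{-j}$ for $j=1,2$. Then $\Psi=\zeta\Phi$ belongs to $H_0^1(B)$ and satisfies
$$-\Delta\Psi-f(\Psi)=\zeta\big(-\Delta\Phi-f(\Phi)\big)+\big(\zeta f(\Phi)-f(\zeta\Phi)\big)-2\operatorname{div}(\Phi\nabla\zeta)+\Phi\Delta\zeta .$$
We estimate the four terms on the right.

- By (7.4) and (7.5), the first has norm at most $\kappa^{-C}A^C\sigma^c$ in $H^{-1}+L^{m_0}$.
- By (7.6), the second has norm at most $A^C\kappa^{1/2}$ in $L^{2^*/p}\subset H^{-1}$.
- By (7.6), the last two have norm $\lesssim A\kappa^{1/2}$ in $H^{-1}(B)$. For the fourth we use the boundary Hardy inequality, in the form $\|h\|_{H^{-1}(B)}\lesssim\|(1-|z|)h\|_2$.

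For $c_1$ small enough, it follows that $\|\Psi-Gf(\Psi)\|_m\le A^C\sigma^c$.

Now let $\Psi_2$ equal $\big(\frac2{1+|z|^2}\big)^\alpha\langle w_\theta\rangle(y(z))$ where $|y(z)|\le1-\nu$, and let it vanish elsewhere. Then $\|\Psi_2\|_\infty\lesssim A\theta^{-\alpha}\le\theta^{-C}$. By (7.3) and (7.6),
$$\int_B|\Psi-\Psi_2|^{2^*}dz\le A^C\nu^{1/2}\le c_0^{2^*},$$
provided $C_3$ is large. Lemma 7.1 therefore gives
$$\|\bar w\|_{L^2(B_{1-\nu/2})}\lesssim\|\Psi\|_2\le\exp(\theta^{-C})\,\sigma^c .$$
Since $\theta\le\nu/2$, we conclude that for $|s|\le1$ and $|y|\le1-\nu$,
$$|w_\theta(s,y)|\lesssim\theta^{-d/2}\big(\sigma+\exp(\theta^{-C})\sigma^c\big)\le\nu,$$
provided $C_4$ is large. Together with (7.3) and (4.2), this yields $\langle\int_B|w|^{2^*}\rangle\le A^C\nu$. For large $C_3$ this contradicts (7.2). ∎

## 8. Below the ground state energy

From now on $u$ is as in Theorem 1.2, and $I$ is its maximal interval of existence. Write $E(u)=E(W)-\varepsilon^2$ with $\varepsilon>0$, and put
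$$K=\|u_t\|_2^2,\qquad D=\|\nabla u\|_2^2,\qquad P=P(u),\qquad X=D/D_W=1-\delta .$$
Since $E(W)=D_W/d$, conservation of energy can be written as
$$K+2\varepsilon^2+\frac{d-2}d\Big(D_WX^{\frac d{d-2}}-P\Big)=D_W\,g(X),\qquad g(X):=\frac2d-X+\frac{d-2}dX^{\frac d{d-2}}. \tag{8.1}$$
By (3.1), each term on the left is nonnegative. As $g(1)=0$, we have $X<1$ throughout $I$. On $[0,1]$ the function $g$ is decreasing and comparable to $(1-X)^2$. Hence
$$\|u[t]\|_{\mathcal H}\lesssim1,\qquad\varepsilon+\|u_t(t)\|_2\lesssim\delta(t). \tag{8.2}$$

Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL, Theorem 1.1] proved, with an explicit constant, that
$$\inf_V\|\nabla(v-V)\|_2^2\lesssim\|\nabla v\|_2^2-D_W^{2/d}\|v\|_{2^*}^2\qquad(v\in\dot H^1).$$
Here $V$ runs over the real multiples of the translates and dilates of $W$. By (8.1), the right side is $\lesssim\delta(t)^2$ when $v=u(t)$ and $\delta(t)\le\frac12$. The multiple must then have modulus $1+O(\delta(t))$. So for each such $t$, after a translation, a rescaling and possibly a change of sign,
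$$\|u[t]-(W,0)\|_{\mathcal H}\lesssim\delta(t). \tag{8.3}$$

In view of (8.2), the next proposition already contains the scattering theorem of [KM], with an explicit bound.

**Proposition 8.1.** *Let $0<\gamma\le1$. If $\delta(t)\ge\gamma$ on an interval $J\subset I$, then $S(J)\le\exp((2/\gamma)^C)$.*

*Proof.* Suppose not. We may then apply Proposition 2.1 on $J$, with $A\simeq1$ and with $\sigma$ a small constant multiple of $\gamma$. We claim that, for $|s|\le1$,
$$Q(w)-\int_B|w|^{2^*}\ge c\gamma\,Q(w)-C\big(\sigma+\|w_s\|_{L^2(B)}\big). \tag{8.4}$$
Granting this, we average in $s$ and use (4.1), (2.4) and (2.5). The result is $\gamma\eta\lesssim\sigma$, which contradicts the choice of $\sigma$.

To prove (8.4), let $v=\chi w(s)$ and $X_v=\|\nabla v\|_2^2/D_W$. By (2.3), $X_v\le X+C\sigma^2\le1-\gamma/2$. Integration by parts gives
$$\|\Lambda v\|_2^2=\|y\cdot\nabla v\|_2^2-\Big(\frac{d^2}4-1\Big)\|v\|_2^2 .$$
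Together with (2.3), this implies
$$Q(w)\ge\|\nabla v\|_2^2-\|\Lambda v\|_2^2-C\sigma^2. \tag{8.5}$$

*Case $X_v\le\frac12$.* Since $\Lambda v=r(\partial_rv+\alpha v/r)$, we have $\|\Lambda v\|_2^2\le a(v)+C\sigma^2$. So (8.5) gives $b(v)\le Q(w)+C\sigma^2$. On the other hand $a(v)b(v)\le D_W^2/16$, and Lemma 3.1 gives
$$P(v)\le(13/16)^{1/(d-2)}\,b(v).$$
These two bounds imply (8.4).

*Case $X_v\ge\frac12$.* Put $\varsigma=\sigma+\|w_s\|_{L^2(B)}$, and note that $\varsigma\lesssim1$. By (2.2), (8.1) and the monotonicity of $g$,
$$\|\Lambda v\|_2^2\le K+C\varsigma\le D_W\,g(X_v)+C\varsigma .$$
By (8.5) and (3.1),
$$Q(w)-P(v)\ge D_W\,H(X_v)-C\varsigma,\qquad H(X):=2X-\frac2d-\Big(2-\frac2d\Big)X^{\frac d{d-2}} .$$
The function $H$ is concave and $H(1)=0$. Moreover $H(\frac12)$ equals $\frac16$, $\frac18$ and $0.096\ldots$ for $d=3,4,5$ respectively. Hence $H(X_v)\gtrsim1-X_v\ge\gamma/2$. Since $Q(w)\lesssim1$, (8.4) follows. ∎

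## 9. Explicit dynamics near the ground state

It remains to study the times at which $\delta$ is small. We follow the scheme of an ejection lemma and a one-pass theorem, due to Nakanishi and Schlag [NS] and carried out for (1.1) in [KNS]. The exit time was analysed in [DM]. We give proofs because the constants in those works come from compactness arguments.

Let $\mathcal Y$ be the $L^2$-normalized eigenfunction of $-\Delta-pW^{p-1}$ for the eigenvalue $-\omega^2$. We have $\omega^2\le p$, and a test function bounds $\omega$ from below. The identity $\mathcal Y=(-\Delta+\omega^2)^{-1}(pW^{p-1}\mathcal Y)$ then bounds $\mathcal Y$ explicitly in $L^1\cap H^2$.

On $\dot H^1$ define
$$\mathcal B(h,h')=\int\nabla h\cdot\nabla h'-pW^{p-1}hh',\qquad\mathcal B_+(h,h')=\mathcal B(h,h')+\omega^2\int h\mathcal Y\int h'\mathcal Y .$$
The form $\mathcal B_+$ is nonnegative. The functions $W_0=x\cdot\nabla W+\alpha W$ and $W_j=\partial_jW$ lie in the kernel of $\mathcal B$, so $\int W_j\mathcal Y=0$ for $0\le j\le d$. Also
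$$\mathcal B(W,h)=-(p-1)\int\nabla W\cdot\nabla h .$$
Finally, if $h$ is orthogonal in $\dot H^1$ to $W,W_0,\dots,W_d$, then
$$\mathcal B(h,h)\ge\frac4{d+4}\|\nabla h\|_2^2; \tag{9.1}$$
see [BE] or [DEFFL, Section 2].

**Lemma 9.1.** *There is $\gamma_1>0$ with the following property. Let $J\subset I$ be an interval on which $\delta\le\gamma_1$, and let $t_0\in J$ satisfy $\delta(t_0)\le2\inf_J\delta$. Normalize $u$ so that $t_0=0$ and (8.3) holds at $t=0$. Then*
$$\delta(t)\simeq\delta(0)e^{\omega|t|}\quad(t\in J),\qquad S(J)=|J|\int W^q+O(1).$$

*Proof.* By symmetry we consider $t\ge0$. Put $h=u-W$, and decompose it orthogonally in $\dot H^1$ as
$$h=aW+\sum_{j=0}^dc_jW_j+h_\perp .$$
We make the bootstrap assumption $\|\nabla h\|_2\le M\delta$. Here $M$ is large, and $\gamma_1$ is chosen so that $M^3\gamma_1$ is small. The implicit constants below do not depend on $M$.

*The unstable coefficient.* Since $\delta=-2a-\|\nabla h\|_2^2/D_W$, we have $|a|\simeq\delta$. Expanding the inequality $E(u)<E(W)$ gives $\mathcal B(h,h)\le C\|\nabla h\|_2^3$. We also have
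$$\mathcal B(h,h)=-(p-1)D_Wa^2+\mathcal B(h_\perp,h_\perp).$$
So (9.1) yields $\|\nabla h_\perp\|_2\lesssim\delta$. Hence $\beta:=|\int h\mathcal Y|$ satisfies $\beta\lesssim\delta$.

For the reverse inequality we apply Cauchy–Schwarz on the complement of the negative mode, as in [GK]:
$$|a|\lesssim|\mathcal B(W,h)|\lesssim\mathcal B_+(h,h)^{1/2}+\beta\lesssim\beta+(M\delta)^{3/2}.$$
Thus $\beta\simeq\delta$. In particular $\int h\mathcal Y$ does not vanish.

*Exponential growth.* By (8.2) and (1.1),
$$|\beta'|\lesssim\beta,\qquad\beta''=\omega^2\beta+O(M^2\beta^2)\ge\tfrac12\omega^2\beta .$$
The choice of $t_0$ ensures that $\beta\gtrsim\beta(0)$. Hence $\beta'$ can remain negative only for a time $O(1)$, during which $\beta\simeq\beta(0)$.

Afterwards $\beta'\ge0$. Then $\beta_+=\beta'+\omega\beta$ is comparable to $\beta$ and satisfies
$$\beta_+'/\beta_+=\omega+O(M^2\beta_+)\ge\omega/2 .$$
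It follows that $\int\beta_+\,dt\lesssim\gamma_1$. Integrating the last equation now gives $\beta(t)\simeq\beta(0)e^{\omega t}$.

*Closing the bootstrap.* We have $\int\nabla h\cdot\nabla W_j=p\int W^{p-1}W_jh$, and $W^{p-1}W_j\in L^2$. Hence $|c_j'|\lesssim\|u_t\|_2\lesssim\delta$, and
$$|c_j(t)|\lesssim\delta(0)+\int_0^t\delta\lesssim\delta(t).$$
Thus $\|\nabla h\|_2\le C\delta$ with $C$ independent of $M$. Taking $M=2C$ closes the bootstrap and proves the first assertion.

*The scattering size.* The function $h$ solves $\Box h=f(W+h)-f(W)$. On intervals $J'\subset J$ of at most a small fixed length, the Strichartz estimates give $\|h\|_{L^q(J'\times\mathbb R^d)}\lesssim\sup_{J'}\delta$. Therefore
$$S(J')=|J'|\int W^q+O\big(\sup_{J'}\delta\big).$$
Cover $J$ by such intervals. By the exponential behaviour of $\delta$, the errors sum to $O(\gamma_1)$. ∎

**Lemma 9.2.** *There is $0<\gamma_2<\gamma_1$ such that the set $\{t\in I:\delta(t)\le\gamma_2\}$ meets at most one connected component of $\{t\in I:\delta(t)\le\gamma_1\}$.*

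*Proof.* Write $\gamma=\gamma_2$ and suppose that the statement fails. After a time translation, there is an interval $[0,T]$ on which $\delta\ge\gamma$, with $\delta(0)=\delta(T)=\gamma$ and $\max_{[0,T]}\delta>\gamma_1$. Normalize $u$ so that (8.3) holds at $t=0$. By Lemma 9.1, $T\ge1$ if $\gamma$ is small.

*A lower bound for $\int\delta$.* Let $J$ be a nondegenerate component of $\{t\in[0,T]:\delta(t)\le\gamma_1\}$. Let $\lambda$ be the scale used to normalize $u$ when Lemma 9.1 is applied to $J$. Since $\delta\ge\gamma$, we have $|J|\lesssim\lambda\log(1/\gamma)$. At one endpoint of $J$ we have $\delta=\gamma_1$, and $\delta\gtrsim\gamma_1$ on the part of $J$ within distance $\lambda$ of that endpoint. Hence $\int_J\delta\gtrsim\gamma_1|J|/\log(1/\gamma)$. Outside these components $\delta\ge\gamma_1$. Therefore
$$\int_0^T\delta\,dt\gtrsim\frac{\gamma_1T}{\log(1/\gamma)}. \tag{9.2}$$

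*An upper bound for $\int\delta$.* Let $R=\gamma^{-1/2}$. The data $(1-\chi(2x/R))u[0]$ have squared norm $\lesssim\gamma^2+R^{2-d}\lesssim\gamma^{1/2}$. Small data theory and finite speed of propagation give
$$\int_{|x|\ge R+t}|\nabla_{t,x}u|^2+\frac{u^2}{|x|^2}+|u|^{2^*}\,dx\lesssim\gamma^{1/2}\qquad(0\le t\le T).$$
Consider the localized virial functional
$$V(t)=\int\chi\Big(\frac x{R+t}\Big)\,u_t\Big(x\cdot\nabla u+\frac{d-1}2u\Big)dx .$$
By (1.1), the preceding bound and (8.2),
$$V'=-\tfrac12(K+D-P)+O(\gamma^{1/2}),\qquad|V(t)|\lesssim(R+t)\,\delta(t).$$
By (3.1), $D-P\ge D(1-X^{2/(d-2)})\gtrsim D\delta$. Also $K+D\ge2E(u)\gtrsim1$, because $\varepsilon\lesssim\gamma$. Hence $K+D-P\gtrsim\delta$. Integrating over $[0,T]$, we obtain
$$\int_0^T\delta\,dt\lesssim\gamma^{1/2}T+(R+T)\gamma\lesssim\gamma^{1/2}T .$$
This contradicts (9.2) for an explicit small $\gamma$. ∎

**Proof of Theorem 1.2.** By (8.2), $\delta_*\gtrsim\varepsilon>0$. If $\delta_*\ge\gamma_2$, Proposition 8.1 gives $S(I)\lesssim1$. Then $I=\mathbb R$ and (1.3) holds.

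Otherwise, let $J$ be the component of $\{\delta\le\gamma_1\}$ which contains $\{\delta\le\gamma_2\}$, as given by Lemma 9.2. Then $\inf_J\delta=\delta_*$. The set $I\setminus J$ consists of at most two intervals, on which $\delta>\gamma_2$. By Proposition 8.1, they contribute $O(1)$ to $S(I)$.

By Lemma 9.1, $J$ is bounded and $S(J)<\infty$. Hence $S(I)<\infty$ and $I=\mathbb R$. It follows that $\delta=\gamma_1$ at both endpoints of $J$. In the normalization of Lemma 9.1, this gives
$$|J|=\frac2\omega\log\frac1{\delta_*}+O(1).$$
The formula for $S(J)$ in that lemma now proves (1.3).

The upper bound in (1.4) follows from (1.3) and $\delta_*\gtrsim\varepsilon$. For the lower bound, take the data $(\mu W,0)$, with $0\le\mu<1$ chosen so that the energy equals $E(W)-\varepsilon^2$. At $t=0$, (8.1) reads $2\varepsilon^2=D_W\,g(X)$. So $\delta_*\le\delta(0)\lesssim\varepsilon$, and (1.3) gives the claim. ∎
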